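\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[letterpaper,margin=1.2in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Stable exponential mixing]{Stable exponential mixing of all orders for partially hyperbolic algebraic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_0$ be an accessible partially hyperbolic affine diffeomorphism of a compact homogeneous space. An example is a translation on a compact quotient of a semisimple Lie group that is partially hyperbolic in each simple factor. We prove that \emph{every} volume preserving diffeomorphism close to $f_0$ in a suitable $C^{k_0}$ topology is exponentially mixing of all orders, at a rate that does not depend on the order. In particular it is Bernoulli and satisfies the central limit theorem. The center may have any dimension, and nothing is assumed about its Lyapunov exponents. This is a quantitative form of the stable ergodicity theorems of Grayson, Pugh and Shub. The proof replaces representation theory by a smoothing estimate for the holonomies of small stable--unstable quadrilaterals.
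\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Under a spectral gap assumption, partially hyperbolic elements of a semisimple group mix exponentially to all orders \cite{BEG}. Wang \cite{W} recently made the rates explicit and showed that regularity is needed only along the dynamical directions. These proofs rest on the unitary representation of the group, which disappears as soon as the map is perturbed. Ergodicity is known to survive perturbation \cite{GPS,PS00}. We show that exponential mixing of all orders survives too.

\subsection{Setting and mixing}
Let $M$ be a closed connected manifold with a smooth probability volume. Let $f_0$ be a volume preserving $C^\infty$ diffeomorphism with the following two properties.
\begin{enumerate}
\item[(A1)] There is a smooth invariant splitting $TM=\bigoplus_\lambda E^\lambda$, indexed by finitely many real numbers, such that $\frac1n\log\|Df_0^nv\|\to\lambda$ uniformly over unit vectors $v\in E^\lambda$. We write $E^s_0,E^c_0,E^u_0$ for the sums over $\lambda<0$, $\lambda=0$, $\lambda>0$.
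\item[(A2)] The smooth sections $Y^s$ of $E_0^s$ and $Y^u$ of $E^u_0$, together with the brackets $[Y^s,Y^u]$, span every tangent space.
\end{enumerate}
Every $f$ near $f_0$ has strong stable and unstable foliations $W^s,W^u$. For a bounded measurable function $v$, the \emph{partial H\"older norm} $\|v\|_{s,\theta}$ is $\sup|v|$ plus the $\theta$-H\"older constant of $v$ along unit discs of $W^s$.

\subsection{Main results}
\subsubsection{Order-two decay}
\begin{theorem}\label{th:A}
Assume \textup{(A1)} and \textup{(A2)}. There are an integer $k_0$ and a neighborhood $\mathcal U$ of $f_0$ among volume preserving $C^{k_0}$ diffeomorphisms with the following property. For every $f\in\mathcal U$ and $\theta\in(0,1]$ there are $C,\eta>0$ such that, for all $w,v$ and $n\ge0$,
\[
\Big|\int w\cdot (v\circ f^n)-\int w\int v\Big|\le Ce^{-\eta n}\|w\|_{C^\theta}\|v\|_{s,\theta}.
\]
\end{theorem}

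\subsubsection{Higher-order mixing}
\begin{theorem}\label{th:B}
Let $f,\theta,\eta$ be as in Theorem \ref{th:A}. For all $l\ge2$ and $n_1<\dots<n_l$,
\[
\Big|\int\prod_{i=1}^l w_i\circ f^{n_i}-\prod_{i=1}^l\int w_i\Big|\le C_l\,e^{-\eta\min_i(n_{i+1}-n_i)}\prod_{i=1}^l\|w_i\|_{C^\theta}.
\]
Moreover, $f$ is Bernoulli, and H\"older observables satisfy the central limit theorem, possibly with zero variance.
\end{theorem}

\begin{corollary}\label{cor:C}
Theorems \ref{th:A} and \ref{th:B} apply to every accessible partially hyperbolic affine diffeomorphism of $G/\Gamma$, where $\Gamma$ is a cocompact lattice in a connected Lie group $G$. For semisimple $G$ they apply to translation by $a$ whenever $\mathrm{Ad}_a$ has an eigenvalue off the unit circle in each simple ideal. They also apply to the induced maps on quotients by compact subgroups that centralize $a$ and act freely.
\end{corollary}

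\begin{remark}
This covers the time-one maps of geodesic flows on closed negatively curved locally symmetric manifolds and of oriented frame flows on closed hyperbolic manifolds. It also covers regular elements of Weyl chamber flows of any rank on compact quotients.
\end{remark}

\begin{remark}
Unlike the rate in \cite{W}, our $\eta$ is not explicit, and we do not claim that it is uniform on $\mathcal U$. Noncompact quotients, and affine maps that are only essentially accessible, are not treated.
\end{remark}

\subsection{Background and comparison with previous results}
\subsubsection{History}
Grayson, Pugh and Shub \cite{GPS} proved stable ergodicity for the time-one map of the geodesic flow of a hyperbolic surface. Pugh and Shub \cite{PS97,PS00} extended this to affine maps, and the perturbations have the Kolmogorov property \cite{BW}. These arguments give no rate. On the problem of finding one, see \cite{Wi} and \cite[Section 1.1]{TZ26}.

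Dolgopyat \cite{D04b} treated generic one-parameter deformations of time-one maps of surface geodesic flows, through their nonzero center exponent. Carrasco, Obata, Saghin and Yang \cite{COSY} obtain exponential mixing for two-dimensional centers that expand on average. The closest result is due to Tsujii and Zhang \cite{TZ26}. They prove exponential mixing for all small volume preserving perturbations of the time-one map of a \emph{generic} volume preserving Anosov flow in dimension \emph{three}. They also treat dissipative perturbations, which we do not.

\subsubsection{What is new}
Here the unperturbed map is algebraic, and all three bundles may have any dimension. Two difficulties follow. First, the irregularity of $E^s\oplus E^u$ used in \cite{Ts,TZ26} is absent for $f_0$, and after perturbation it may appear in some directions and on some leaves only. Second, the holonomies of the center neither commute nor preserve a metric.

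\subsection{Comparison with previous methods}
Cancellation from non-integrability goes back to Dolgopyat \cite{D98}. Finite-dimensional approximations of holonomies appear in the theory of templates \cite{Ts,TZ23,EPZ}, and Section \ref{sec:spaces} is a variant of the normal forms of Guysinsky and Katok \cite{GK}. Proposition \ref{pr:bil} is a fractal uncertainty principle in the spirit of \cite{DJ}. We prove it by an Erd\H os--Kahane count of large Fourier coefficients; compare \cite{Kh}. The passage to a free nilpotent group is borrowed from Rothschild and Stein \cite{RS}. The use of $L^2$ bounds to control operator norms follows the pattern of \cite{BoG}. The deduction of all orders from partial regularity is the one in \cite{W}; see also \cite{D04}.

\subsection{Proof strategy}
A correlation at time $2N$ is the pairing of a function almost constant along $W^u$ with a function almost constant along $W^s$. We show that high center frequencies contribute little to this pairing.

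Each small stable--unstable quadrilateral, with legs $p$ and $q$, defines a diffeomorphism of a center leaf. Up to a tiny error it is the time-one map of a field $\sum a_i(p)b_j(q)X_{ij}$, where the $a_i$ and $b_j$ lie in invariant finite-dimensional spaces (Section \ref{sec:spaces}). The fields $X_{ij}$ span the center (Section \ref{sec:span}). The functions $a_i,b_j$ oscillate at most scales, which makes random products of these diffeomorphisms smoothing (Section \ref{sec:cancel}).

Both properties may fail along some orbits. By accessibility, such orbits are exponentially rare either in unstable leaves or in stable leaves, and either alternative is enough. Section \ref{sec:two} combines these facts.

\section{Notations and preparative steps}\label{sec:prep}

\subsection{Basic notations}
Let $d=\dim M$. We assume $E^c_0\neq0$, since the Anosov case is classical. The exponents $\vartheta,\kappa,\Lambda,k,k_1$, and those denoted by $K$ or $A$ with or without indices, depend only on $f_0$. After all of them we choose a small $\epsilon>0$, an adapted metric, $k_0$ and $\mathcal U$. Then we fix $f\in\mathcal U$. The positive constants $C,c,\beta$ may depend on $f$. Throughout, $m$ is a large integer, and
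\[
r=e^{-m},\qquad T=A_0m,
\]
where $A_0\ge10$ is fixed in Section \ref{sec:nil}. We use the following known facts, valid for small $\mathcal U$.
\begin{enumerate}
\item[(F1)] The splitting in (A1) persists as a continuous splitting, with growth rates within $\epsilon$ of the numbers $\lambda$. There are invariant foliations $W^{cs},W^{cu},W^c$. Their leaves, and the subfoliations $W^s\subset W^{cs}$ and $W^u\subset W^{cu}$, have any prescribed finite smoothness, with jets continuous on $M$ \cite{HPS,PSW97}. Note that $E_0^{cs}$ and $E_0^{cu}$ are tangent to smooth foliations, since (A1) forces their Frobenius tensors to vanish.
\item[(F2)] These bundles and all local holonomies are H\"older, with an exponent uniform on $\mathcal U$ \cite{PSW97,PSW12}. The foliations $W^s,W^u$ are absolutely continuous, with H\"older Jacobians and conditional densities.
\item[(F3)] The map $f_0$ is accessible by Chow's theorem. Hence $f$ is accessible \cite{PS97} and mixing \cite{BW}.
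\item[(F4)] Let $\mathcal G^u$ be the set of invariant probabilities with absolutely continuous conditionals on $W^u$. It is compact, convex and closed under taking ergodic components. The conditionals are equivalent to leaf volume, and the supports are $W^u$-saturated \cite[Section 11.2]{BDV}. If $\varphi$ is continuous and $t>\max_{\nu\in\mathcal G^u}\nu(\varphi)$, then $\{\sum_{j<n}\varphi\circ f^j\ge tn\}$ has measure at most $Ce^{-cn}$ in every unit unstable disc \cite[Theorem 1]{D04}. The same holds for the corresponding set $\mathcal G^s$ of $f^{-1}$.
\end{enumerate}
Let $\vartheta\in(0,1)$ be a uniform H\"older exponent, small enough for Section \ref{sec:coord}. It suffices to prove Theorem \ref{th:A} for a fixed power of $f$. So we may assume
\[
\|Df|_{E^s}\|,\ \|Df^{-1}|_{E^u}\|\le e^{-\kappa},\qquad \|Df^{\pm1}|_{E^c}\|\le e^{\epsilon},\qquad\|Df^{\pm1}\|\le e^{\Lambda},
\]
where $\kappa\vartheta\ge5$ and $\Lambda$ is an integer. We scale the metric so that discs of radius $10$ are local. Put
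\[
B^u_n(x)=f^{-n}W^u_1(f^nx),\qquad B^s_n(x)=f^{n}W^s_1(f^{-n}x).
\]
Two points of a local center-stable leaf at distance $O(r)$ remain $r^{1/2}$-close for $Am$ iterates, for each exponent $A$ that we use.

\subsection{Local coordinates}\label{sec:coord}
Near a point $x$ we use the exponential chart, and we parametrize center leaves by their $E^c_x$ coordinate. For $p\in W^s_{loc}(x)$ and $q\in W^u_{loc}(x)$ let
\[
W(p,q)=W^{cu}_{loc}(p)\cap W^{cs}_{loc}(q).
\]
Given base points $p_0,q_0$, the \emph{quadrilateral holonomy} $Q_{p,q}$ is the composition of stable and unstable holonomies
\[
W(p_0,q_0)\to W(p,q_0)\to W(p,q)\to W(p_0,q)\to W(p_0,q_0).
\]
We denote it by $H_{p,q}$ when $p_0=q_0=x$. Let $[p,q,z]$ be the image of $z$ under $W(x,x)\to W(p,x)\to W(p,q)$. These coordinates and their inverse are $\vartheta$-H\"older. The holonomies are bounded in $C^3$, so by interpolation they are $\vartheta$-H\"older in $(p,q)$ as $C^1$ maps.

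Local unstable leaves are the level sets of $(p,z)$, and local stable leaves are the level sets of $(q,H_{p,q}z)$. By transversality, the distance from $x$ to $[p,q,z]$ is comparable to $|p|+|q|+|z|$. The \emph{box} at $x$ is the set where this distance is at most $Cr$. We may enlarge $C$ finitely many times.

Volume may be singular in these coordinates, but this is invisible at the scales we need. Call $\Phi$ \emph{tame} if $\|\Phi\|_{C^{1/A'}}\le r^{-A'}$, where $A'$ is fixed in Section \ref{sec:two}.

\begin{lemma}\label{le:prod}
There is a measure $d\mu_x=c_x\,dp\,dq\,dz$, with $c_x^{\pm1}$ bounded, such that every tame $\Phi$ supported in the box satisfies
\[
\Big|\int\Phi\,d\vol-\int\Phi\,d\mu_x\Big|\le r^c\int|\Phi|\,d\vol+r^{3d}.
\]
\end{lemma}
\begin{proof}
We stop the usual proof of absolute continuity at a finite time $n=A''m$. Let $y\in W^{cs}_{loc}(x)$ lie in the box, and let $h:W^u_{Cr}(x)\to W^u(y)$ be the center-stable holonomy. Put $h_n=f^{-n}\circ\pi\circ f^n$, where $\pi$ slides $f^nq$ to $W^u_{loc}(f^nh(q))$ along the smooth center-stable foliation of $f_0$. Then $h_n$ is a $C^1$ embedding within $e^{-n}$ of $h$. The orbits of $q$ and $h_n(q)$ are $Cr^{1/2}$-close up to time $n$. By the chain rule, $h_n$ has Jacobian $1+O(nr^{\vartheta/2})$.

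Now disintegrate volume along $W^u$ over $W^{cs}_{loc}(x)$, and disintegrate the latter along $W^s$ over $W(x,x)$. On the box, the densities are constant up to factors $1+O(r^\vartheta)$. Change variables in each unstable leaf by $h_n$, and in each stable leaf by its analogue for $f^{-1}$. If $A''$ is large in terms of $A'$, replacing these maps by the true holonomies changes the integrand by $o(r^{3d})$.
\end{proof}

\subsection{Exceptional orbits}
The set $\mathcal G=\mathcal G^u\cap\mathcal G^s$ contains volume. The support of a measure in $\mathcal G$ is saturated by both foliations. By accessibility,
\begin{equation}\label{eq:supp}
\text{almost every ergodic component of any $\nu\in\mathcal G$ has support $M$.}
\end{equation}

\begin{lemma}\label{le:exc}
Let $\Omega$ be open, with $\nu(\Omega)=1$ for all $\nu\in\mathcal G$, and let $\gamma>0$. There are a compact set $\mathcal C_\gamma\subset\Omega$ and Lipschitz functions with $\varphi^u+\varphi^s\ge\mathbf 1_{M\setminus\mathcal C_\gamma}$ such that the following holds. Put
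\[
\mathcal B^*=\Big\{\sum_{|j|\le T}\varphi^*\circ f^j\ge\gamma m/10\Big\},\qquad *\in\{s,u\}.
\]
Then $f^{-T}\mathcal B^u$ has measure at most $r^c$ in every unit unstable disc, and $f^T\mathcal B^s$ has measure at most $r^c$ in every unit stable disc.
\end{lemma}
\begin{proof}
By Dini's theorem on $\mathcal G$, there is a Lipschitz $\varphi\ge0$, equal to $1$ outside a compact subset of $\Omega$, with $\max_{\mathcal G}\nu(\varphi)<\gamma/(100A_0)$. The minimax theorem, with $\psi$ ranging over Lipschitz functions, gives
\[
\inf_\psi\ \max_{\nu\in\mathcal G^u,\ \nu'\in\mathcal G^s}\big(\nu(\varphi-\psi)+\nu'(\psi)\big)=\max_{\nu\in\mathcal G}\nu(\varphi).
\]
After adding a constant to $\psi$, we get $\varphi=\varphi^u+\varphi^s$ with $\max_{\mathcal G^*}\nu(\varphi^*)<\gamma/(100A_0)$. Now apply (F4).
\end{proof}

\section{Invariant function spaces on leaves}\label{sec:spaces}

We work on unstable leaves. The same constructions for $f^{-1}$ give objects on stable leaves, and superscripts $u,s$ distinguish the two when needed. Set
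\[
k_1=\Lambda+2,\qquad K_0=\Lambda k_1,\qquad K_1=8K_0+10.
\]
The integer $K>K_1+2$ is fixed in Section \ref{sec:two}, in terms of $K_1,d,\vartheta$ only.

\subsection{Jets}
Let $\mathcal J\to M$ be the bundle of $K$-jets of submanifolds of dimension $\dim E^{cs}$ that carry a foliation of dimension $\dim E^s$. In a chart, a foliated manifold through $y$ that is close to $(W^{cs},W^s)$ has a unique parametrization
\begin{equation}\label{eq:param}
(x_c,x_s)\mapsto y+\big(U(x_c,x_s),\ x_c+V(x_c,x_s),\ x_s\big),\qquad U(0)=0,\quad V(x_c,0)=0,
\end{equation}
whose leaves are the sets $x_c=\text{const}$. The Taylor coefficients of $U,V$ are fiber coordinates on $\mathcal J$. The map $f$ lifts to a map $\hat f$ of $\mathcal J$, and the jets of $(W^{cs},W^s)$ form a continuous invariant section $\sigma$. Fix $k>K+\dim\mathcal J$, large enough for the stable construction too.

Filter the tangent space of $\mathcal J|_{W^u(x)}$ at $\sigma(x)$ by the order of the jets. The graded pieces are sums of the spaces
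\[
\mathrm{Hom}(S^iE^c\otimes S^jE^s,E^u)\quad(i,j\ge0),\qquad \mathrm{Hom}(S^iE^c\otimes S^jE^s,E^c)\quad(j\ge1),
\]
with $i+j\le K$, and $D\hat f$ acts on them through $Df$. Each is expanded at a rate larger than $4$. So for small $\rho$ and an adapted metric, $\hat f^{-1}$ maps the ball $\hat W_\rho(fx)\subset\mathcal J|_{W^u(fx)}$ about $\sigma(fx)$ into $\hat W_\rho(x)$. On these balls, the derivatives of $\hat f^{-n}$ of orders $1,\dots,k$ are $O(e^{-4n})$. The set $\hat W(x)=\bigcup_n\hat f^n\hat W_\rho(f^{-n}x)$ depends only on the leaf of $x$ and contains $\sigma(W^u(x))$.

We consider functions modulo constants, and represent them by functions vanishing at the base point. Let $\|F\|_x$ be the $C^k$ norm on $\hat W_\rho(x)$, and let $j_xF$ be the $(k-1)$-jet at $\sigma(x)$. Taylor's formula and the chain rule give
\begin{equation}\label{eq:LY}
\|F\circ\hat f^{-n}\|_{f^nx}\le C\big(e^{-4n}|j_xF|+e^{-4kn}\|F\|_x\big).
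\end{equation}

The cocycle $j_xF\mapsto j_{fx}(F\circ\hat f^{-1})$ is block triangular. By (F1), the rates of its diagonal blocks lie within $O(\epsilon)$ of a finite set determined by $f_0,K,k$. Choose $\omega_1\in(K_0,K_0+1)$ and $\omega\in(K,K+1)$ outside this set. By \cite{SS}, the bundle of jets has a continuous invariant splitting $J^1\oplus J^2\oplus J^3$. The uniform contraction rates are below $\omega_1$ on $J^1$, between $\omega_1$ and $\omega$ on $J^2$, and above $\omega$ on $J^3$. Iterating \eqref{eq:LY} with a large fixed step gives
\begin{equation}\label{eq:fast}
\|F\circ\hat f^{-n}\|_{f^nx}\le C\|F\|_x\cdot
\begin{cases}e^{-\omega_1n}&\text{if } j_xF\in J^2\oplus J^3,\\ e^{-\omega n}&\text{if } j_xF\in J^3.\end{cases}
\end{equation}

\subsection{The spaces}
Let $\mathcal P_x$ consist of the $C^k$ functions on $\hat W(x)$ with $\|F\circ\hat f^n\|_{f^{-n}x}=O(e^{\omega n})$ as $n\to+\infty$.

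\begin{lemma}\label{le:P}
The family $\mathcal P_x$ is invariant and constant along unstable leaves. The map $j_x:\mathcal P_x\to J^1_x\oplus J^2_x$ is an isomorphism, and its inverse is continuous in $x$.
\end{lemma}
\begin{proof}
The definition is unchanged if $\rho$ is decreased, as one sees by shifting $n$. Since backward orbits in a leaf converge to each other, the first claim follows. The growth bound forces $j_xF\in J^1\oplus J^2$. If $j_xF=0$, then \eqref{eq:LY} gives $\|F\|_x\le Ce^{(\omega-4k)n}$ for all $n$. The same holds along the backward orbit, so $F=0$.

Given a jet in $J^1_x\oplus J_x^2$, let $P_n$ be the polynomial representing its pull-back to $f^{-n}x$. Then $P_{n+1}\circ\hat f^{-1}-P_n$ has zero jet and norm $O(e^{\omega n})$. By \eqref{eq:LY}, the functions $P_n\circ\hat f^{-n}$ converge geometrically, uniformly in $x$, to an element of $\mathcal P_x$ with the given jet.
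\end{proof}

For a $C^k$ function $F$, let $\bar F\in\mathcal P_x$ be defined by $j_x(F-\bar F)\in J^3$. By \eqref{eq:fast},
\begin{equation}\label{eq:bar}
F\circ\sigma=\bar F\circ\sigma+O(e^{-Kn}\|F\|_x)\quad\text{on }B^u_n(x),\text{ for large }n.
\end{equation}
Let $\mathcal I_x\subset\mathcal P_x$ consist of the functions that are constant on $\sigma(W^u(x))$. Then $\mathcal V_x=\mathcal P_x/\mathcal I_x$ is a finite-dimensional space of continuous functions $h=F\circ\sigma$ on $W^u(x)$, modulo constants. Its quotient norm $|h|_x$ satisfies
\begin{equation}\label{eq:norms}
\begin{gathered}
|h\circ f^{-n}|_{f^nx}\le Ce^{-4n}|h|_x,\qquad |h|_x\le C|h\circ f^{-1}|_{fx},\\
\osc_{W^u_1(x)}h\le C|h|_x,\qquad |h|_y\le C|h|_x\quad(y\in W^u_1(x)).
\end{gathered}
\end{equation}

The rank of the restriction of $\mathcal V_x$ to $W^u_{1/10}(x)$ is lower semicontinuous in $x$. Let $D$ be its maximum, and let $\Omega^u$ be the open set where it equals $D$. Backward iteration shrinks every disc, so $\dim\mathcal V_x\le D$ for all $x$. Thus on $\Omega^u$ the restriction is injective and $\mathcal I_x$ is continuous. For compact $\mathcal C\subset\Omega^u$ we obtain
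\begin{equation}\label{eq:remez}
\osc_{W^u_{1/10}(x)}h\ge c_{\mathcal C}|h|_x\qquad(x\in\mathcal C,\ h\in\mathcal V_x).
\end{equation}

\begin{lemma}\label{le:full}
If $\nu\in\mathcal G$, then $W^u(x)\subset\Omega^u$ for $\nu$-almost every $x$.
\end{lemma}
\begin{proof}
By \eqref{eq:supp} and (F4), a dense set of points of almost every leaf visits $\Omega^u$ at arbitrarily large times. Pulling back, we find that every open subset of the leaf contains a disc on which the restriction has rank $D$.
\end{proof}

Although $\sigma$ need not be differentiable, its graph has tangent vectors in a weak sense.

\begin{lemma}\label{le:tan}
For volume almost every $x$, each vector of $E^u_x$ has a lift $\partial\in T_{\sigma(x)}\hat W(x)$ with the following property. If $F$ is $C^k$ and $F\circ\sigma=O(e^{-(\Lambda+1)n})$ on $B^u_n(x)$ as $n\to\infty$, then $\partial F=0$.
\end{lemma}
\begin{proof}
Let $\mathcal E_x\subset T_{\sigma(x)}\hat W(x)$ be the common kernel of the differentials of elements of $\mathcal I_x$. This is a measurable invariant bundle. Fix a leaf and a basis of $\mathcal I$ on it. Each subset of the basis cuts out a $C^k$ manifold where its differentials are independent, and $\mathcal E_x$ is the tangent space at $\sigma(x)$ to one of these finitely many manifolds. By Sard's theorem, $\mathcal E_x$ projects onto $E^u_x$ at almost every point of the leaf. By absolute continuity and the Oseledets theorem, at almost every $x$ each vector has a lift $\partial\in\mathcal E_x$ with $|D\hat f^n\partial|\le e^{(\Lambda+o(1))n}$.

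Now $\partial(F-\bar F)=0$ by \eqref{eq:fast}. Put $h=\bar F\circ\sigma$. Since $\partial$ annihilates $\mathcal I_x$,
\[
|\partial\bar F|\le C|D\hat f^n\partial|\,|h\circ f^{-n}|_{f^nx}.
\]
Along return times to a compact subset of $\Omega^u$, the right side tends to zero by \eqref{eq:bar} and \eqref{eq:remez}.
\end{proof}

\subsection{Cubes}\label{sec:cubes}
Each unstable leaf $W$ has nested measurable partitions into \emph{cubes}, such that a cube $R$ of generation $j$ has a center $y_R$ with
\[
W^u_{1/10}(f^jy_R)\subset f^jR\subset W^u_1(f^jy_R).
\]
They are built as in \cite{Ch}: take maximal $\frac12$-separated sets in the leaves $f^jW$, and attach each point of generation $j+1$ to the point of generation $j$ nearest to its preimage. By bounded distortion, each child $R'$ of $R$ carries a proportion at least $c$ of its volume.

Let $|h|'_R=|h\circ f^{-j}|_{f^jy_R}$. Put $|h|_R=C\sup2^i|h|'_{R''}$, where $R''$ ranges over the descendants of $R$ and $i\ge0$ is their relative depth. By \eqref{eq:norms} the two norms are comparable, and for some constant $B$,
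\begin{equation}\label{eq:tree}
\osc_Rh\le|h|_R,\qquad 2|h|_{R'}\le|h|_R\le B|h|_{R'}.
\end{equation}
Call $R$ \emph{$\delta$-regular} if $\osc_Rh\ge\delta|h|_R$ for all $h\in\mathcal V$.

\subsection{Expansion of the quadrilateral holonomy}
Let $\iota_0,\dots,\iota_K$ be the numbers with $\sum\iota_iP(i)=P'(0)$ for all polynomials $P$ of degree at most $K$. If a vector field $X$ is $O(r)$ in $C^{K+1}$, then for any $C^{K+1}$ map $\Phi$,
\begin{equation}\label{eq:interp}
\sum_i\iota_i\Phi(\exp(iX)z)=D\Phi\cdot X(z)+O(\|\Phi\|_{C^{K+1}}r^{K+1}).
\end{equation}

\begin{lemma}\label{le:exp}
Let $p_0,q_0$ lie in the box at $x$. There are vector fields $X_{p,q}$ on $E^c_x$ such that
\[
Q_{p,q}(z)=\exp(X_{p,q})z+O(r^K)\qquad(p\in B^s_{m-1}(p_0),\ q\in B^u_{m-1}(q_0),\ |z|\le Cr).
\]
Here $X_{p,q}$ is a sum of boundedly many terms $a(p)b(q)X'$. In each term, $a\in\mathcal V^s$ and $b\in\mathcal V^u$ vanish at the base points and satisfy $|a|_{p_0},|b|_{q_0}\le C$, while $X'$ has compact support and is bounded in every $C^l$.
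\end{lemma}
\begin{proof}
The map $Q_{p,q}$ is built from four foliated manifolds, through $p_0,p,q_0,q$, by transverse intersections. Perform the same construction with the polynomial parametrizations \eqref{eq:param} of four jets $\sigma^s(p_0),j^s,\sigma^u(q_0),j^u$. This gives a map $\mathsf Q(j^s,j^u)$, smooth in all its arguments on a fixed neighborhood. It is the identity if $j^s=\sigma^s(p_0)$ or $j^u=\sigma^u(q_0)$.

Take $j^s=\sigma^s(p)$ and $j^u=\sigma^u(q)$. These jets are within $O(r^4)$ of the base jets, so $\mathsf Q-\mathrm{id}=O(r^4)$ in every $C^l$. By the implicit function theorem, $\mathsf Q=Q_{p,q}+O(r^K)$ for $|z|\le Cr$. Put $\mathsf X=\sum_i\iota_i\mathsf Q^i$, the interpolating vector field of \cite{GV}. A map near the identity embeds in a flow up to any finite order, so \eqref{eq:interp} gives $\exp\mathsf X=\mathsf Q+O(r^K)$.

Finally, expand $\mathsf X$ to order $K$ in each of $j^s$ and $j^u$ about the base jets. No term is constant in either variable. Replace each monomial $F$ in $j^s$, and each monomial $F$ in $j^u$, by $\bar F$. By \eqref{eq:bar} the error is $O(r^K)$.
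\end{proof}

When $p_0=q_0=x$, the construction does not depend on $m$. Evaluated at $z=0$, it gives a tensor
\[
\Psi_x\in\mathcal P^s_x\otimes\mathcal P^u_x\otimes E^c_x,\qquad \Psi_x(p,q)=X_{p,q}(0).
\]
Choosing the charts continuously, we may assume that $\Psi_x$ is continuous in $x$.

\section{Quantitative non-integrability}\label{sec:span}

\subsection{Main result}
\begin{proposition}\label{pr:span}
There is a nonempty open set $O$ with the following property. Let $y\in O$, let $\mathcal C\subset\Omega^s\cap\Omega^u$ be compact, and suppose $f^{-n'}y,f^{n}y\in\mathcal C$ with $n,n'\ge0$. Then every unit $\alpha\in(E^c_y)^*$ satisfies
\[
\sup\big\{|\alpha\Psi_y(p,q)|:\ p\in B^s_{n'}(y),\ q\in B^u_n(y)\big\}\ge c_{\mathcal C}\,e^{-\omega_1(n+n')}.
\]
\end{proposition}

\subsection{Proof of Proposition \ref{pr:span}}
Extend $\alpha\in(E^c_x)^*$ by zero on $E^s\oplus E^u$. Transporting it by unstable holonomy gives a continuous section $\alpha^u$ of $T^*M$ along $W^u(x)$ that annihilates $E^s\oplus E^u$. Its restriction to $TW^{cu}$ is $C^k$. Call $\alpha$ \emph{$u$-smooth} if $\alpha^u(q)=\tilde\alpha^u(q)+O(|q|^{k_1})$ near $x$ for some $C^k$ section $\tilde\alpha^u$. Define $\alpha^s$ and \emph{$s$-smooth} in the same way. The $u$-smooth covectors form a measurable invariant subbundle.

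Fix finitely many fields $Y^s,Y^u$ that realize (A2). In this subsection, $o(1)$ denotes a quantity that is uniformly small when $\mathcal U$ is small.

\begin{lemma}\label{le:rigid}
For almost every $x$, every $u$-smooth unit covector at $x$ satisfies $|D\tilde\alpha^u(x)|\le C_0$ and $|d(\tilde\alpha^u(Y^s))_x|=o(1)$. Here $C_0$ is uniform on $\mathcal U$.
\end{lemma}
\begin{proof}
Let $\alpha_n$ be the push-forward of $\alpha$ by $f^n$, normalized to unit length. Let $\tilde\alpha_n$ be the push-forward of $\tilde\alpha^u$ with the same normalization. On $W^u_1(f^nx)$ we have $|\tilde\alpha_n-\alpha_n^u|=O(e^{(2\Lambda-\kappa k_1)n})\to0$, and $\alpha^u_n$ is uniformly bounded. The chain rule and interpolation give
\[
\|\tilde\alpha_{n+1}\|_{C^{k_1}}\le e^{2\Lambda-\kappa k_1}\|\tilde\alpha_n\|_{C^{k_1}}+C\|\tilde\alpha_n\|_{C^{k_1-1}}\le\tfrac12\|\tilde\alpha_n\|_{C^{k_1}}+C'\|\tilde\alpha_n\|_{C^0},
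\]
with constants uniform on $\mathcal U$. So $\|\tilde\alpha_n\|_{C^{k_1}}$ is eventually below a uniform constant.

Since $E^s$ is close to $E^s_0$, the function $\tilde\alpha_n(Y^s)$ is eventually $o(1)$ in $C^0$. By interpolation it is $o(1)$ in $C^1$. Thus both bounds hold at $f^nx$ for all large $n$, uniformly in $\alpha$ by linearity. Poincar\'e recurrence gives them at almost every $x$.
\end{proof}

Let $\mathcal Z_x=\mathcal I_x+j_x^{-1}(J^2_x)\subset\mathcal P_x$. By \eqref{eq:fast}, its elements are $O(e^{-\omega_1n})$ on $\sigma(B^u_n(x))$.

\begin{lemma}\label{le:nonzero}
For almost every $x$ and every $\alpha\ne0$, the image of $\alpha\Psi_x$ in $(\mathcal P^s_x/\mathcal Z^s_x)\otimes(\mathcal P^u_x/\mathcal Z^u_x)$ is nonzero.
\end{lemma}
\begin{proof}
Suppose that it vanishes for a unit $\alpha$.

\emph{Step 1: $\alpha$ is smooth on both sides.} Let $p'\in E^s_x$, and let $\partial$ be its lift from the stable version of Lemma \ref{le:tan}. Then $\partial$ annihilates $\mathcal Z^s_x$ and every difference $F-\bar F$. Applied in the first variable, it sends $\alpha\Psi_x$ into $\mathcal Z^u_x$. Since $\mathsf Q$ is the identity at $j^s=\sigma^s(x)$ and $\sum i\iota_i=1$, we have $\partial\mathsf X=\partial\mathsf Q$. As $B^u_n(x)$ contains the disc of radius $e^{-\Lambda n}$, we obtain
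\begin{equation}\label{eq:flat}
\alpha\big(\partial\mathsf Q(\cdot,\sigma^u(q))(0)\big)=O(|q|^{k_1}).
\end{equation}

We compute the left side. Let $j^s_t$ be a curve tangent to $\partial$. The second leg of the polynomial quadrilateral lies in a leaf $L_t$, which is the graph of a map $\ell_t:E^u_x\to E^{cs}_x$ and passes within $O(t^2)$ of the base point of $j^s_t$. The variation $V=\partial_t\ell_t|_{t=0}$ is smooth, and $V(0)=p'$. The end of this leg moves with velocity $V$ modulo the tangent space of $L_0$. The third leg projects this velocity along the stable direction, and the fourth transports it back by unstable holonomy.

So the left side of \eqref{eq:flat} equals $\alpha^u(q)(V(q))+O(|q|^{K-1})$. As $p'$ runs through a basis, the fields $V$ span a smooth complement to $TW^{cu}$ near $x$. Hence $\alpha$ is $u$-smooth. The same argument for $\mathsf Q^{-1}$ shows that it is $s$-smooth.

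\emph{Step 2: the bracket vanishes.} Let $q'\in E^u_x$. Differentiating $\tilde\alpha^u(V)=O(|q|^2)$ in the chart gives
\[
D_{q'}\tilde\alpha^u(p')+\alpha(D_{q'}V)=0.
\]
Let $e(j^s)$ be the vector tangent to the leaf of $j^s$ whose $E^u_x$ component is $q'$. The function $F(j^s)=\tilde\alpha^s(e(j^s))$ satisfies $F(\sigma^s(p))=O(|p|^{k_1})$. So $\partial F=0$ by Lemma \ref{le:tan}. Since $\partial e=D_{q'}V$, this says
\[
D_{p'}\tilde\alpha^s(q')+\alpha(D_{q'}V)=0.
\]
Therefore $D_{q'}\tilde\alpha^u(p')=D_{p'}\tilde\alpha^s(q')$.

Take for $p',q'$ the projections of $Y^s(x),Y^u(x)$ to $E^s_x,E^u_x$. By Lemma \ref{le:rigid} and its stable version, the two sides equal $-\alpha(D_{Y^u}Y^s)+o(1)$ and $-\alpha(D_{Y^s}Y^u)+o(1)$. So $\alpha$ is $o(1)$ on all the vectors $Y^s$, $Y^u$ and $[Y^s,Y^u]$. This contradicts (A2).
\end{proof}

On an open dense subset of $\Omega^s\cap\Omega^u$, the spaces $\mathcal Z^s,\mathcal Z^u$ have locally constant dimension and are continuous. So there is a nonempty open set $O$ on which the image in Lemma \ref{le:nonzero} has norm at least $c$ for all unit $\alpha$. For $y\in O$, choose unit functionals $\ell^s,\ell^u$ on the two quotients with $|(\ell^s\otimes\ell^u)(\alpha\Psi_y)|\ge c$. Since $\mathcal P^u/\mathcal Z^u$ is an invariant quotient both of $J^1$ and of $\mathcal V^u$,
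\[
|\ell^u(h)|\le Ce^{\omega_1n}|h\circ f^{-n}|_{f^ny}\le C_{\mathcal C}\,e^{\omega_1n}\osc_{B^u_n(y)}h.
\]
The same holds for $\ell^s$, and Proposition \ref{pr:span} follows. \qed

\subsection{Good points}
Let $\Omega$ be the set of $x\in\bigcup_{t\ge0}f^{-t}O$ whose closed unit unstable disc lies in $\Omega^u$ and whose closed unit stable disc lies in $\Omega^s$. It is open. By \eqref{eq:supp} and Lemma \ref{le:full}, it has full measure for every $\nu\in\mathcal G$. We apply Lemma \ref{le:exc} to it.

A point $q$ of an unstable leaf is \emph{$\gamma$-good} if $f^jq\in\mathcal C_\gamma$ for all but $\gamma m$ of the times $j\in[0,T]$. For points $p$ of stable leaves we use $f^{-j}$ instead. By \eqref{eq:remez}, there is $\delta(\gamma)>0$ such that all but $\gamma m$ of the cubes of generation at most $T$ containing a $\gamma$-good point are $\delta(\gamma)$-regular.

A point is \emph{good} if it is $\gamma$-good for each $\gamma$ in a finite list $\mathfrak G$. The list does not depend on $m$. Its first entry is chosen in the next proof, and the others in Section \ref{sec:nil}.

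\begin{corollary}\label{cor:span}
If $p_0,q_0$ in Lemma \ref{le:exp} are good, then $\sup_{p,q}|\xi\cdot X_{p,q}(z)|\ge r^{K_1}|\xi|$ for all covectors $\xi$ and all $|z|\le Cr$. The supremum is over the range of that lemma.
\end{corollary}
\begin{proof}
Put a small $\gamma_0$ in $\mathfrak G$. Let $y_0$ be the point of $W(p_0,q_0)$ with coordinate $z$. For $T$ steps, its forward orbit is $r^{1/2}$-close to that of $q_0$, and its backward orbit is $r^{1/2}$-close to that of $p_0$. So $y=f^ty_0$ lies in $O$ for some $0\le t\le\gamma_0m+C$. Moreover, Proposition \ref{pr:span} applies to $y$ with a fixed $\mathcal C$ and some $n,n'\in[3m,4m]$.

A quadrilateral at $y$ with legs $p'\in B^s_{n'}(y)$ and $q'\in B^u_n(y)$ is the $f^t$-image of a quadrilateral $Q_{p,q}$ in the range of Lemma \ref{le:exp}. Apply that lemma and \eqref{eq:interp} to the first $K$ iterates of both holonomies. This gives
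\[
Df^t\,X_{p,q}(z)=\Psi_y(p',q')+O(e^{Ct}r^K).
\]
For small $\gamma_0$ the error is $O(r^{K-1})$. Also $Df^t$ distorts $E^c$ by at most $r^{-1}$. The claim follows since $8\omega_1+1<K_1<K-2$.
\end{proof}

\section{Smoothing by quadrilateral holonomies}\label{sec:cancel}

\subsection{Main result}
Let $R^s\subset W^s(x)$ and $R^u\subset W^u(x)$ be cubes of generation $m$ in the box at $x$, containing good points $p_0,q_0$. Let $\nu^s,\nu^u$ be their normalized volumes, restricted to good points. Each has mass at most one. For functions of $(p,z)$, Sobolev norms are taken in $z$ and then in $L^2(\nu^s)$.

\begin{proposition}\label{pr:local}
There is $\beta>0$ with the following property. Let $u(p,z)$ be supported in $|z|\le Cr$, with
\[
\|u\|_{L^2}\le1,\qquad\|u\|_{H^{-1}}\le r^{2K_1+3},\qquad\|u\|_{H^1}\le r^{1-K/(2d+2)}.
\]
Then $\big\|\int u(p,Q_{p,q}^{-1}z)\,d\nu^s(p)\big\|_{L^2(\nu^u\times dz)}\le r^\beta$.
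\end{proposition}

Choose Auerbach bases $a=(a_i)$ and $b=(b_j)$ of $\mathcal V^s,\mathcal V^u$ for the norms $|\cdot|_{R^s},|\cdot|_{R^u}$, vanishing at $p_0,q_0$. Thus the basis vectors and the coordinate functionals have norm one. By \eqref{eq:norms}, Lemma \ref{le:exp} and Corollary \ref{cor:span},
\begin{equation}\label{eq:Xij}
X_{p,q}=\sum a_i(p)b_j(q)X_{ij},\quad\|X_{ij}\|_{C^l}\le C_lr^2,\quad\max_{i,j}|\xi\cdot X_{ij}(z)|\ge cr^{K_1}|\xi|,
\end{equation}
where the last bound holds for $|z|\le Cr$.

\subsection{A bilinear estimate}
\begin{proposition}\label{pr:bil}
For each $\tau\in(0,1)$ there are $\beta(\tau),\gamma_1,\gamma_2>0$ such that the following holds whenever $\gamma_1,\gamma_2\in\mathfrak G$. If $r^{-\tau}\le|\zeta|\le r^{-A_0/3}$ and $|\phi|,|\phi'|\le1$, then
\[
\Big|\iint e^{i\sum\zeta_{ij}a_i(p)b_j(q)}\phi'(p)\phi(q)\,d\nu^s(p)\,d\nu^u(q)\Big|\le r^{\beta(\tau)}.
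\]
\end{proposition}
\begin{proof}
Write $F_p=\sum\zeta_{ij}a_i(p)b_j\in\mathcal V^u$. We use the same $B$ in \eqref{eq:tree} on both sides.

\emph{Step 1: $F_p$ is spread out.} Some coordinate $h=\sum_i\zeta_{ij}a_i$ has $|h|_{R^s}\ge cr^{-\tau}$. For the first $n=\lfloor\tau m/(2\log B)\rfloor$ generations below $R^s$, we have $|h|_R\ge cr^{-\tau/2}$. Put $\gamma_1=\tau/(8\log B)$ and choose $\ell$ with $2^{-\ell}\le\delta(\gamma_1)/4$.

Let $Z=\{|h-t|\le1\}$, for any real $t$. By \eqref{eq:tree}, each $\delta(\gamma_1)$-regular cube in this range has a descendant of relative depth $\ell$ that misses $Z$. Each good point has at least $n/(2\ell)$ such ancestors with generations in one residue class modulo $\ell$. Conditioning successively within each class gives $\nu^s(Z)\le\ell(1-c^\ell)^{n/(2\ell)}$. So for some $\beta_0>0$,
\begin{equation}\label{eq:frost}
\nu^s\{p:|F_p-F|_{R^u}\le1\}\le r^{\beta_0}\qquad\text{for all }F\in\mathcal V^u.
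\end{equation}

\emph{Step 2: a maximal function.} For a cube $R\subset R^u$, let $\mathbb E_R$ denote the average over $R$, and put
\[
M_R(F)=\mathbb E_R\big(\mathbf 1_{\rm good}\,\phi\,e^{iF}\big),\qquad S_R(F)=\max_{g\in\mathcal V^u}\frac{|M_R(F+g)|}{1+|g|_R}\le1.
\]
By \eqref{eq:tree}, $S_R(F)$ is a submartingale on the tree of cubes. If $y\in R$ and $|h|_R\le1$, then
\begin{equation}\label{eq:bern}
|M_R(F+h)-e^{ih(y)}M_R(F)|\le C|h|_RS_R(F).
\end{equation}
Indeed, $t\mapsto e^{-ith(y)}M_R(F+th)$ has spectrum in $[-|h|_R,|h|_R]$ and is bounded by $S_R(F)(1+|t||h|_R)$. Writing it as its convolution with a rescaled Schwartz function bounds its derivative on $[0,1]$.

Fix $\gamma_2>0$ and $\delta=\delta(\gamma_2)$. Given $\ell$ and $\varsigma>0$, call $R$ \emph{aligned for $F$} if $S_R(F)>0$ and $S_{R'}(F)\le(1+\varsigma)S_R(F)$ for all descendants $R'$ of relative depth $\ell$. We claim that, for large $\ell$ and then small $\varsigma$, every $\delta$-regular cube aligned for both $F$ and $F'$ satisfies
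\begin{equation}\label{eq:gap}
|F-F'|_R\le1\ \Longrightarrow\ |F-F'|_R\le1/B.
\end{equation}

Let $g$ realize $S_R(F)$. Alignment gives
\[
|M_{R'}(F+g)|\le(1+\varsigma)\frac{1+|g|_R/2}{1+|g|_R}\,|M_R(F+g)|.
\]
Since $M_R$ is the average of the $M_{R'}$, we get $|g|_R=O(\varsigma)$ and $M_{R'}(F+g)=(1+o(1))M_R(F+g)$ as $\varsigma\to0$. Then \eqref{eq:bern} yields
\[
|M_R(F)|=(1+o(1))S_R(F),\qquad M_{R'}(F)=(1+o(1))M_R(F).
\]
The same holds for $F'$. Apply \eqref{eq:bern} to $h=F'-F$ on each $R'$, and divide by $M_R(F)$. We find that $e^{ih}$ is constant on $R$ up to $C2^{-\ell}|h|_R+o(1)$. By regularity, $\delta|h|_R\le C2^{-\ell}|h|_R+o(1)$. This proves \eqref{eq:gap}.

\emph{Step 3: large coefficients are often aligned.} Let $n=\lceil A_0m/2\rceil$, and suppose $|M_{R^u}(F)|\ge r^{\beta'}$. Write $S^{(i)}$ for the value of $S(F)$ on the descendants of $R$ of relative depth $i$, and put $Z_R=\sum_{i<\ell}\mathbb E_R(S^{(i)})^2$. The expected increment of $Z$ from $R$ to a child is
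\[
\mathbb E_R(S^{(\ell)})^2-S_R^2\ge\mathbb E_R(S^{(\ell)}-S_R)^2\ge0.
\]
If $R$ is not aligned, this is at least $c^\ell\varsigma^2S_R^2$. Since $Z_R\le\ell\,\mathbb E_R(S^{(\ell)})^2$, it is then at least $c'Z_R$, where $c'=c'(\ell,\varsigma)>0$.

Let $\#$ count the unaligned proper ancestors of a cube in $R^u$. Then $Z_R(1+c')^{-\#}$ is a submartingale. It starts at a value at least $r^{2\beta'}$. Also $Z_R\le\ell$, and $Z_R=0$ if $R$ has no good point. For small $\beta'$ we conclude that the cubes of relative depth $n$ that contain a good point and have $\#\le\gamma_2m$ fill a proportion at least $r^{3\beta'}$ of $R^u$.

\emph{Step 4: counting.} Consider the functions $F_p$ with $|M_{R^u}(F_p)|\ge r^{\beta'}$. Let $\Xi$ be a maximal subset of them with mutual distances greater than $1$ in $|\cdot|_{R^u}$. By Step 3 and the pigeonhole principle, there are a chain $R^u=R_0\supset\dots\supset R_n$, a set $J$ of at most $2\gamma_2m$ indices, and a subset $\Xi'\subset\Xi$ with
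\[
|\Xi|\le r^{-3\beta'}|\Xi'|\sum_{i\le2\gamma_2m}\binom ni,
\]
such that $R_j$ is $\delta$-regular and aligned for every element of $\Xi'$ whenever $j<n$ and $j\notin J$.

In $|\cdot|_{R_n}$, the diameter of $\Xi'$ is at most $C2^{-n}r^{-A_0/3}\le1/B$. A subset of $\Xi'$ of diameter at most $1/B$ at level $j+1$ has diameter at most $1$ at level $j$. If $j\notin J$, this improves to $1/B$ by \eqref{eq:gap}. If $j\in J$, the subset splits into at most $(5B)^D$ pieces of diameter at most $1/B$. Hence $|\Xi'|\le(5B)^{2D\gamma_2m}$.

Choosing $\gamma_2$ and then $\beta'$ small, we get $|\Xi|\le r^{-\beta_0/2}$. By \eqref{eq:frost}, the integral in the statement is at most
\[
\int|M_{R^u}(F_p)|\,d\nu^s(p)\le r^{\beta'}+r^{\beta_0/2}.\qedhere
\]
\end{proof}

\subsection{A random walk on a nilpotent group}\label{sec:nil}
Let $\mathfrak n=\mathfrak n_1\oplus\dots\oplus\mathfrak n_K$ be the free nilpotent Lie algebra of step $K$ on generators $e_{ij}$. We identify it with its group $\mathcal N$, and write $\mathcal N_j$ for the quotient of step $j$. By Lemma \ref{le:P}, $\dim\mathcal N\le K_2$ for some $K_2$ depending only on $f_0$. Put
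\[
A=K(K_2+2),\qquad A_0=9A,\qquad g(p,q)=\exp\sum a_i(p)b_j(q)e_{ij}.
\]
For fixed $p_1,p_{l+1}\in R^s$, let $\mu^l$ be the image of $\prod_{i=2}^{l}d\nu^s(p_i)\prod_{i=1}^ld\nu^u(q_i)$ under the map
\[
\prod_{i=1}^lg(p_i,q_i)\,g(p_{i+1},q_i)^{-1}.
\]

\begin{lemma}\label{le:nil}
There are $l$ and a list $\mathfrak G$ such that the Euclidean Fourier transform satisfies $|\widehat{\mu^l}(\zeta)|\le r^A$ for $r^{-1}\le|\zeta|\le r^{-A}$, uniformly in $p_1,p_{l+1}$.
\end{lemma}
\begin{proof}
\emph{A convolution inequality.} Let $j\ge2$. Let $\mu_1,\dots,\mu_n$ be complex measures of total variation at most one on a fixed compact subset of $\mathcal N_j$. Suppose each $|\mu_i|$ projects to a density of $L^2$ norm at most $L$ on $\mathcal N_{j-1}$, where $L\ge1$. For $\chi\in\mathfrak n_j^*$, a subscript $\chi$ denotes the Fourier transform in the central variable. We claim
\begin{equation}\label{eq:moyal}
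\|(\mu_1*\dots*\mu_n)_\chi\|_{L^2(\mathcal N_{j-1})}\le L\min\big(1,CL|\chi|^{-1/2}\big)^{n-1}.
\end{equation}

Convolution acts on these transforms through the unitary representation $\pi$ induced from the central character. Choose unit vectors $Y\in\mathfrak n_1$ and $Y'\in\mathfrak n_{j-1}$ with $|\chi[Y,Y']|\ge c|\chi|$. The orthogonality relations for the Heisenberg group give
\[
\iint|\langle\pi(e^{sY}e^{tY'})v,v'\rangle|^2\,ds\,dt\le C|\chi|^{-1}\|v\|^2\|v'\|^2.
\]
Averaging over left translates gives the same bound for the integral over a compact subset of $\mathcal N_{j-1}$. So $\|\pi(\mu_i)\|\le CL|\chi|^{-1/2}$ by the Cauchy--Schwarz inequality, and \eqref{eq:moyal} follows. By Plancherel's theorem in $\chi$, a convolution of $K_2+2$ such measures has a density of $L^2$ norm at most $CL^{K_2+1}$ on $\mathcal N_j$.

\emph{Choice of thresholds.} Put $\tau_1=1/2$, $\tau_2=\beta(1/2)/C_*$ and $\tau_{j+1}=\tau_j/C_*$ for $j\geq2$, with $C_*$ large in terms of $K_2$. Write $\zeta=(\zeta_1,\dots,\zeta_K)$, and let $j$ be the largest index with $|\zeta_j|\ge r^{-\tau_j}$.

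We treat the factor $e^{i\zeta_{>j}\cdot g}$ as a weight. If $g$ is a fixed polynomial in $n'$ bounded real variables, this weight has a Fourier expansion in those variables with $\ell^1$ norm $O(r^{-n'\tau_{j+1}})$.

\emph{The case $j=1$.} Expand the weight in the variables $a(p_i),b(q_i)$. The remaining phase is $\sum_i\zeta_1\big((a(p_i)-a(p_{i+1}))\otimes b(q_i)\big)$. Once the variables with odd index are fixed, the integral factors over the pairs $(p_i,q_i)$ with $i$ even. Proposition \ref{pr:bil} bounds the total by
\[
C_l\,r^{-2lK_2\tau_2+\lfloor l/2\rfloor\beta(1/2)},
\]
which is at most $r^A$ for large $l$.

\emph{The case $j\ge2$.} Let $\tau_0>0$ be small in terms of $\tau_K,K,K_2$. Add to $\mathfrak G$ the entries that Proposition \ref{pr:bil} requires for $\tau=1/2$ and $\tau=\tau_0$. Fixing every $l_0$-th variable $p_i$ writes $\mu^l$ as an average of convolutions of measures $\mu^{l_0}$. Convolve each factor with a smooth probability density at scale $r^{2A+1}$. This changes $\widehat{\mu^l}(\zeta)$ by $O(r^{A+1})$.

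For large $l_0$, the factorization used above shows that the abelian projection of $\mu^{l_0}$ has Fourier transform at most $r^{3AK_2}$ in the range $r^{-\tau_0}\le|\zeta_1|\le r^{-3A}$. So the abelian projection of each smoothed factor has $L^2$ norm $O(r^{-\tau_0K_2})$. By induction on the step, a block of boundedly many factors has $L^2$ norm at most $L=r^{-\tau_K/4}$ on $\mathcal N_{j-1}$.

Use $n$ such blocks, expand the weight in the $n$ block variables, and apply \eqref{eq:moyal} with $\chi=\zeta_j$. The result is at most
\[
C_n\,r^{-nK_2\tau_{j+1}}L^n\,r^{(n-1)\tau_j/2},
\]
which is $O(r^{A+1})$ for large $n$. One large, sufficiently divisible $l$ serves for all $j$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:local}}
Put $\lambda_1=r^{-2K_1-2}$ and $\lambda_2=r^{-K/(2d+2)}$. Let $Y(z)$ be the result of applying $\exp X_{p_i,q_i}$ and then $\exp(-X_{p_{i+1},q_i})$ to $z$, successively for $i=1,\dots,l$. Let $\mathbb E$ denote the integral that defines $\mu^l$. We first show
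\begin{equation}\label{eq:osc}
|\mathbb E\,e^{i\xi\cdot Y(z)}|\le C\lambda_2r^K\qquad(\lambda_1\le|\xi|\le\lambda_2,\ |z|\le Cr).
\end{equation}

Embed $\mathcal N$ in the tensor algebra truncated at degree $K$. Substituting $X_{ij}$ for $e_{ij}$ turns $g\in\mathcal N$ into a differential operator $\mathsf D_g$. Put $P(g)=(\mathsf D_g\,\mathrm{id})(z)$. This is a polynomial in $g$ with bounded coefficients, and $P(g)=z+O(r^2)$ on compact sets. Taylor's formula gives $Y(z)=P(g)+O(r^K)$, where $g$ is the product defining $\mu^l$. It also gives
\[
\tfrac d{dt}\big|_{t=0}P(g\exp te_{ij})=X_{ij}(P(g))+O(r^K)
\]
on compact sets, since each $g$ there is a bounded product of exponentials of elements of $\mathfrak n_1$. By \eqref{eq:Xij}, $|\nabla(\xi\cdot P)|\ge cr^{K_1}|\xi|$ on these sets.

Multiply $e^{i\xi\cdot P}$ by a fixed cutoff equal to $1$ on the support of $\mu^l$. The Fourier transform of the product has $L^1$ norm $O(r^{-KK_2})$, and its tail beyond $r^{-A}$ is smaller than any power of $r$. By Lemma \ref{le:nil} we may replace $\mu^l$, with error $O(r^K)$, by its smooth truncation to frequencies at most $2r^{-1}$. This is a function whose derivatives of order $n$ are $O(r^{-K_2-n})$. Each integration by parts now gains a factor $O(|\xi|^{-1}r^{-2K_1})=O(r^2)$. This proves \eqref{eq:osc}.

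Define
\[
\mathcal Tu(q,z)=\int u(p,\exp(-X_{p,q})z)\,d\nu^s(p),\qquad \mathcal T'v(p,z)=\int v(q,\exp(X_{p,q})z)\,d\nu^u(q).
\]
The function in the proposition differs from $\mathcal Tu$ by $O(r^K\|u\|_{H^1})=O(r)$ in $L^2$. The Jacobians are $1+O(r)$, so $\|\mathcal T'-\mathcal T^*\|=O(r)$.

The parts of $u$ with frequency below $\lambda_1$ or above $\lambda_2$ have norm $O(r)$. On the remaining part, Fourier inversion and \eqref{eq:osc} bound $(\mathcal T'\mathcal T)^l$ pointwise on $|z|\le Cr$ by $C\lambda_2^{d+1}r^K=O(r)$. By the spectral theorem and Jensen's inequality,
\[
\|\mathcal Tu\|^{2l}\le\langle(\mathcal T^*\mathcal T)^lu,u\rangle=O(r).
\]
This proves the proposition. \qed

\section{Exponential order-$2$ mixing}\label{sec:two}

\subsection{Main result}
All functions in this section are real. Let $\mathcal Lw=w\circ f^{-1}$ and
\[
\mathbb B_t=\{w:\|w\|_{L^2}\le1,\ \|w\|_{\rm Lip}\le e^t\},
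\]
where the Lipschitz norm includes the supremum.

Take a finite smooth partition of unity $(\chi_i)$ subordinate to small foliation boxes of $W^s$. Let $\mathbb E_i$ be the conditional expectation on the plaques of the $i$-th box. Choose H\"older functions $\chi_i'\ge0$, supported in the boxes, with $\mathbb E_i\chi'_i=1$ on the support of $\chi_i$. Put
\[
\mathcal Ag=\sum_i\chi_i'\,\mathbb E_i(\chi_ig),\qquad\mathcal A^*v=\sum_i\chi_i\,\mathbb E_i(\chi'_iv).
\]
Both operators are bounded on $L^2$ and $L^\infty$, and they map $C^\theta$ to $C^{\theta\vartheta}$. The operator $\mathcal A^*$ averages over local stable leaves, and $\mathcal A^*v$ is $C\|v\|_\infty$-Lipschitz along them.

The next theorem says that, modulo functions with small stable averages, the dynamics takes frequency $e^{2t}$ to frequency $e^t$ in time $O(t)$.

\begin{theorem}\label{th:half}
There are integers $A_1,A_2$ and $\beta>0$ with the following property. Let $m$ be large and $N=A_2m$. For each $w\in\mathbb B_{2A_1m}$ there is $w_1\in(1+r^\beta)\mathbb B_{A_1m}$ with
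\[
\|\mathcal A\mathcal L^N(\mathcal L^Nw-w_1)\|_{L^2}\le r^\beta.
\]
\end{theorem}

\subsection{Proof of Theorem \ref{th:half}}
\emph{Step 1: construction of $w_1$.} Put $u=\mathcal L^Nw$. Take a partition of unity $(\psi)$ by $C/r$-Lipschitz functions supported in balls of radius $r$, with bounded overlap. In the box at the center $x$ of each ball, define $\bar u(p,z)=u([p,x,z])$. Let $\phi_\rho$ denote an even, nonnegative, compactly supported mollifier at scale $\rho$. Put
\[
\rho_1=r^{2K_1+5},\qquad\rho_2=\rho_1^{(d+3)/\vartheta},\qquad u'=\phi_{\rho_1}*_z\bar u,\qquad u''=\phi_{\rho_2}*_pu'.
\]
We will choose $A_2$ so that $|u-\bar u|\le r^{10d+10A_1}$. Lemma \ref{le:prod} then gives $\|\bar u\|_{L^2(dp\,dz)}\le Cr^{-d}$ on the box. So $w_1'=\sum\psi u''$ has $C^\vartheta$ norm at most $Cr^{-d-1}\rho_2^{-d-1}$.

Each $\psi$ varies by $O(r)$ at the scales of the two convolutions. Jensen's inequality and Lemma \ref{le:prod} therefore give
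\[
\|w_1'\|^2_{L^2}\le\sum\int\psi|u''|^2\le\sum\int\psi|u|^2+O(r^c)\le1+O(r^c).
\]
Mollify $w_1'$ to obtain $w_1$ with $|w_1-w_1'|\le r$ and $\|w_1\|_{\rm Lip}\le r^{-A_1}$. This defines $A_1$ in terms of $K_1,d,\vartheta$ only. Now fix $K=(2d+2)(2A_1+6)$, which determines $A_0$.

Let $g=\mathcal L^N(u-w_1)$ and $v=(\mathcal A^*\mathcal Ag)\circ f^N$. Then
\[
\|\mathcal Ag\|^2_{L^2}=\langle u-w_1,v\rangle,\qquad\|v\|_{L^2}\le C,\qquad\|v\|_\infty\le Cr^{-2A_1}.
\]
Choose $A_2\ge2A_1$ so large that, for $0\le j\le T$, the function $u\circ f^j$ varies by at most $r^{10d+10A_1}$ on unit unstable discs, and $v\circ f^{-j}$ varies by at most the same amount on unit stable discs. Finally choose $A'$ so that all integrands in this proof are tame.

In each box, $v$ equals a function $\bar v(q,H_{p,q}z)$ up to this negligible error. By Lemma \ref{le:prod} and bounded overlap, it suffices to prove
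\begin{equation}\label{eq:goal}
\sum\Big|\int\psi\,(\bar u-u'')\,\bar v(q,H_{p,q}z)\,d\mu_x\Big|\le r^c.
\end{equation}
We note that the squared $L^2(\mu_x)$ norms of $\bar u$ and $\bar v$ have bounded sums over the boxes.

\emph{Step 2: the term $u'-u''$.} Move the convolution in $z$ to the other factor, which becomes
\[
\int\phi_{\rho_1}(z-H_{p,q}^{-1}z')\,\psi([p,q,H^{-1}_{p,q}z'])\,|\det DH_{p,q}^{-1}(z')|\,\bar v(q,z')\,dz'.
\]
The kernel is $\vartheta$-H\"older in $p$, with constant $C\rho_1^{-d-1}$. Convolution in $p$ at scale $\rho_2$ thus changes this function by $O(r\|\bar v(q,\cdot)\|_{L^2})$. The contribution to \eqref{eq:goal} is $O(r)$.

\emph{Step 3: removal of bad pairs.} Along center leaves, $u$ has Lipschitz constant at most $r^{-2A_1}e^{\epsilon N}\le r^{-2A_1-1}$. With $\rho_3=r^{2A_1+2}$, we may therefore replace $\bar u-u'$, with error $O(r)$, by
\[
\tilde u=(\phi_{\rho_3}-\phi_{\rho_1})*_z\bar u.
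\]

Suppose that $p$ or $q$ is not $\gamma$-good for some $\gamma\in\mathfrak G$. The orbit of $[p,q,z]$ shadows the past of $p$ and the future of $q$ for $T$ steps. So for one $*\in\{s,u\}$,
\[
\sum_{|j|\le T}\varphi^*(f^j[p,q,z])\ge\gamma m/4\qquad\text{for all }|z|\le Cr.
\]
Call such a pair $*$-bad. Lemma \ref{le:exc} and the choice of $A_2$ give
\[
\int_{\mathcal B^u}|u|^2+\int_{\mathcal B^s}|v|^2\le Cr^c.
\]
We transfer this to $\mu_x$ by Lemma \ref{le:prod}, using a Lipschitz cutoff of the Birkhoff sum between $\gamma m/10$ and $\gamma m/4$. Convolution in $z$ is bounded on $L^2$ for each fixed $(p,q)$. Hence, summed over the boxes, the integral of $|\tilde u|^2$ over $u$-bad pairs and that of $|\bar v|^2$ over $s$-bad pairs are $O(r^c)$. By the Cauchy--Schwarz inequality, bad pairs contribute $O(r^{c/2})$ to \eqref{eq:goal}.

\emph{Step 4: good pairs.} Split the remaining integral over products $R^s\times R^u$ of cubes of generation $m$, with good base points $p_0,q_0$. The cubes have diameter $O(r^\kappa)$, and $\kappa\vartheta\ge5$. So $\psi([p,q,z])$ may be replaced by $\psi_0(z)=\psi([p_0,q_0,z])$, and $Q_{p,q}$ has Jacobian $1+O(r)$.

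For each $p$, change the variable $z$ by the holonomy
\[
W(x,x)\to W(p,x)\to W(p,q_0)\to W(p_0,q_0).
\]
In the new variable, $\psi_0\tilde u$ times the Jacobian is a function $u_*(p,z)$, and the second factor has the form $v_*(q,Q_{p,q}z)$. The holonomies are bounded in $C^2$. Writing $\|\bar u\|$ for the $L^2(\nu^s\times dz)$ norm on the box, we get
\[
\|u_*\|_{L^2}\le C\|\bar u\|,\qquad\|u_*\|_{H^{-1}}\le Cr^{-1}\rho_1\|\bar u\|,\qquad\|u_*\|_{H^1}\le C\rho_3^{-1}\|\bar u\|.
\]
By the choice of $\rho_1$ and $K$, Proposition \ref{pr:local} applies to $u_*/(C\|\bar u\|)$. So the product $R^s\times R^u$ contributes at most $Cr^c$ times the product of the $L^2(\mu_x)$ norms of $\bar u$ and $\bar v$ over it. Summing with the Cauchy--Schwarz inequality proves \eqref{eq:goal}. \qed

\subsection{Low frequencies}
\begin{lemma}\label{le:low}
If $w$ is Lipschitz with zero mean, then $\|\mathcal A\mathcal L^nw\|_{L^2}\to0$.
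\end{lemma}
\begin{proof}
Let $\Pi$ be the orthogonal projection onto the functions that are essentially constant on stable plaques in every foliation box. It commutes with $\mathcal L$, and $\Pi\mathcal A=\Pi$. We claim that $\Pi w=0$. We may assume $\|w\|_{L^2}\le1$.

Fix $\delta>0$ and a large $m_0$. Apply Theorem \ref{th:half} successively with $m=2^jm_0,2^{j-1}m_0,\dots,m_0$. This gives $N_j$ such that $\mathcal L^{N_j}\Pi\,\mathbb B_{2^{j+1}A_1m_0}$ lies within $\delta$ of the compact set $2\Pi\,\mathbb B_{A_1m_0}$. Any finite part of the orbit $(\mathcal L^nw)$ lies in $\mathbb B_{2^{j+1}A_1m_0}$ for large $j$. Since $\mathcal L$ is an isometry, the orbit $(\mathcal L^n\Pi w)$ is totally bounded. By mixing it tends weakly to zero, so $\Pi w=0$.

Now $\|\mathcal A\mathcal L^nw\|^2=\langle w,v_n\rangle$, where $v_n=(\mathcal A^*\mathcal A\mathcal L^nw)\circ f^n$. The functions $v_n$ are uniformly bounded, and their oscillation on stable plaques tends to zero. So every weak limit point is fixed by $\Pi$, and $\langle w,v_n\rangle\to0$.
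\end{proof}

\subsection{Proof of Theorem \ref{th:A}}
Let $\int v=0$ and $\|v\|_{s,\theta}\le1$. Then for every $g$,
\begin{equation}\label{eq:avg}
|\langle g-\mathcal Ag,v\circ f^n\rangle|\le Ce^{-\theta n}\|g\|_{L^2}.
\end{equation}
For small $\lambda>0$ put
\[
\mathsf w(t)=(2-1/t)e^{\lambda t},\qquad \mathsf b(n)=\sup_{t\ge1}\ \sup_{w\in\mathbb B_t}\frac{|\langle w,v\circ f^n\rangle|}{\mathsf w(t)}\le1.
\]
Suppose $\|g\|_{L^2}\le1$ and $\|g\|_{C^\vartheta}\le e^t$. Mollification writes $g=\sum_{j\ge0}g_j$ with $g_j\in Ce^{-j}\mathbb B_{3(t+j)/\vartheta}$. So for some $C_1$ independent of $\lambda$,
\begin{equation}\label{eq:holder}
|\langle g,v\circ f^n\rangle|\le C_1e^{C_1\lambda t}\,\mathsf b(n).
\end{equation}
We prove $\mathsf b(n)\le C_2e^{-\eta n}$ by induction on $n$. The constants are chosen in the order $t_1,n_1,\lambda,\eta,C_2$, with $\eta<\theta/4$. Let $w\in\mathbb B_t$.

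\emph{Case I: $t\ge t_1$.} Put $m=\lceil t/(2A_1)\rceil$ and $N=A_2m$, so that $A_1m\le2t/3$. Take $\eta$ so small that $4\eta N\le\lambda t$ for all such $t$. If $n<4N$, the required bound is trivial. Otherwise let $w_1$ be given by Theorem \ref{th:half}, and put $g=\mathcal L^N(\mathcal L^Nw-w_1)$. Then
\[
\langle w,v\circ f^n\rangle=\langle w_1,v\circ f^{n-N}\rangle+\langle g,v\circ f^{n-2N}\rangle.
\]
We have $\|\mathcal Ag\|_{C^\vartheta}\le e^{Cm}$. For small $\lambda$, the induction hypothesis, \eqref{eq:avg} and \eqref{eq:holder} bound the right side by
\[
C_2e^{\lambda t-\eta n}\Big[(1+e^{-\beta m})\Big(2-\frac3{2t}\Big)+Ce^{-\beta m/2}+Ce^{-\theta n/4}\Big].
\]
Since $n\ge t$, the bracket is at most $2-1/t$ once $t_1$ is large. This choice of $t_1$ does not depend on $\lambda$.

\emph{Case II: $t\le t_1$.} We may subtract the mean of $w$. By Lemma \ref{le:low} and the compactness of $\mathbb B_{t_1}$, there is $n_1$ with $\|\mathcal A\mathcal L^{n_1}w\|_{L^2}\le1/(8C_1)$ for all such $w$. For small $\lambda$ and $n\ge2n_1$, \eqref{eq:avg} and \eqref{eq:holder} give
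\[
|\langle w,v\circ f^n\rangle|\le\tfrac14\mathsf b(n-n_1)+Ce^{-\theta n/2}.
\]
This is at most $C_2e^{-\eta n}$ if $\eta$ is small and $C_2$ is large. A large $C_2$ also covers $n<2n_1$.

The induction is complete. Mollifying a $\theta$-H\"older function $w$ as in \eqref{eq:holder}, with $\lambda$ small in terms of $\theta$, proves Theorem \ref{th:A}. \qed

\section{Higher order exponential mixing}

\subsection{Proof of Theorem \ref{th:B}}
The norm $\|\cdot\|_{s,\theta}$ is submultiplicative, and $\|w\circ f^n\|_{s,\theta}\le C\|w\|_{C^\theta}$ for $n\ge0$. So the function $v=\prod_{i\ge2}w_i\circ f^{n_i-n_2}$ satisfies $\|v\|_{s,\theta}\le C^l\prod_{i\ge2}\|w_i\|_{C^\theta}$, whatever the times are. Theorem \ref{th:A} gives
\[
\int\prod_{i\ge1}w_i\circ f^{n_i}=\int w_1\int\prod_{i\ge2}w_i\circ f^{n_i}+O\Big(C^le^{-\eta(n_2-n_1)}\prod_i\|w_i\|_{C^\theta}\Big),
\]
and the estimate follows by induction on $l$.

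Exponential mixing of all orders implies the central limit theorem \cite{BG}. An exponentially mixing $C^2$ diffeomorphism preserving a smooth measure is Bernoulli \cite{DKR}. \qed

\subsection{Proof of Corollary \ref{cor:C}}
In the right-invariant trivialization, the derivative of an affine map is an automorphism of $\mathfrak g$. Let $\mathfrak g_\lambda$ be the sum of its generalized eigenspaces for eigenvalues of modulus $e^\lambda$. These spaces give (A1). Since $[\mathfrak g_\lambda,\mathfrak g_{\lambda'}]\subset\mathfrak g_{\lambda+\lambda'}$, the space
\[
\mathfrak h=\sum_{\lambda\ne0}\mathfrak g_\lambda+\sum_{\lambda>0}[\mathfrak g_\lambda,\mathfrak g_{-\lambda}]
\]
is an ideal. Accessibility classes lie in orbits of the corresponding subgroup. So accessibility forces $\mathfrak h=\mathfrak g$, which is (A2).

For a translation on a semisimple group, $\mathfrak h$ is the sum of the simple ideals in which $\mathrm{Ad}_a$ has an eigenvalue off the unit circle. Finally, (A1) and (A2) pass to the quotient by a compact group that centralizes $a$ and acts freely. \qed

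\end{document}
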